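# Reentrance at Every Temperature in the Diluted Edwards–Anderson Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ferromagnetic phase boundary of the bond-diluted Gaussian Edwards–Anderson model on $\mathbb Z^d$, $d\ge2$, is reentrant at every temperature below the Nishimori point, however weak the dilution. The boundary bends away from the vertical at least quadratically. For diluted $\pm J$ couplings we obtain strict reentrance on a dense set of temperatures. For the undiluted Gaussian model we obtain a weaker, finite-size statement: at every temperature other than that of the Nishimori point, the displacement in a system of side $L$ is at least $L^{-o(1)}$. The proofs treat the Gibbs measure as a mismatched decoder and construct an auxiliary channel on which this decoder performs as before while the optimal decoder performs strictly worse.

## I. Introduction

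We consider the Ising spin glass on $\mathbb Z^d$ with independent couplings biased towards ferromagnetism. Its phase diagram contains a distinguished curve, the Nishimori line, which meets the boundary of the ferromagnetic phase at the Nishimori point. Disorder that destroys ferromagnetism on this line destroys it at every temperature [1]. Below the Nishimori point the boundary is therefore either vertical or *reentrant*. In the second case a ferromagnet can lose its order by being cooled.

Nishimori [2] and Kitatani [3] argued that the boundary is vertical, and Le Doussal and Harris [4] argued that its tangent at the Nishimori point is. Simulations indicate reentrance [5], [6], and reentrance has been related to temperature chaos [7].

Rigorous results are scarce. The closest is due to Pei [8], who shows that the boundary is vertical for the Sherrington–Kirkpatrick model and reentrant near the triple point for $p$-spin models with $p\ge3$. In finite dimension, [8] proves reentrance on one periodic planar lattice at one disorder strength, by a decorated-bond mechanism.

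In this paper we settle the question for the diluted Gaussian model on the hypercubic lattice, in every dimension $d\geq2$ and at every temperature. We also exclude a vertical segment at the Nishimori disorder for the diluted $\pm J$ model. We do not settle the undiluted case, for which we prove a finite-size result.

The method comes from the converse of Asadi Kangarshahi and Guillén i Fàbregas for mismatched decoding [9]. They bound a fixed decoder on the true channel by the optimal decoder on an auxiliary channel, coupled to the true one so that errors carry over. Here the fixed decoder is the Gibbs measure at the wrong temperature, and the auxiliary channel moves probability between outputs that this decoder cannot tell apart.

Moitra, Perry and Wein [10] used changes at vertices of degree two to shift the threshold of the block model. To turn a local loss of information into a shift of the threshold, we adapt the differential inequality of Aizenman and Grimmett [11] to the quadratic information measure used in [12], [13]. The undiluted case also uses moment matching, a standard device in minimax lower bounds.

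Section II fixes notation and Section III states the results. Section IV constructs the auxiliary channel. Sections V and VI compare it with the true channel, and Section VII proves the main theorem. Sections VIII and IX treat binary couplings and the undiluted model.

## II. Notation and Preliminaries

We work on the torus $(\mathbb Z/L\mathbb Z)^d$, $d\ge2$. For an edge $e=\{a,b\}$ write $\sigma_e=\sigma_a\sigma_b$. Let $\nu_0$ be either the standard Gaussian law or the uniform law on $\{\pm1\}$, and put
$$\nu=\rho\,\delta_0+(1-\rho)\nu_0 .$$
The dilution $\rho$ lies in $[0,1)$, and is positive in the binary case. Powers of $\nu$ are also denoted by $\nu$.

For $\mu>0$ let $w_\mu(0)=1$ and $w_\mu(y)=e^{\mu y}/\int e^{\mu y'}\nu_0(dy')$ for $y\ne0$. The couplings $J_e$ are independent with law $w_\mu\nu$. Thus an edge is absent with probability $\rho$. Otherwise its coupling is $N(\mu,1)$ in the Gaussian case, and equals $-1$ with probability $1/(1+e^{2\mu})$ in the binary case.

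Let $\langle\cdot\rangle_{\beta,J}$ be the Gibbs average for the weight $\exp(\beta\sum_eJ_e\sigma_e)$, with $\beta=\infty$ understood as a limit. For vertices $x,x'$ put
$$G_L(\beta,\mu)=\mathbb E\langle\sigma_x\sigma_{x'}\rangle_{\beta,J},$$
and let $\bar G_L$ be its average over $x,x'$. The point $(\beta,\mu)$ is *ferromagnetic* if $\limsup_L\bar G_L(\beta,\mu)>0$. The Nishimori line is $\beta=\mu$. Define
$$\mu_c(\beta)=\inf\{\mu:(\beta,\mu)\text{ is ferromagnetic}\},\qquad \mu_N=\inf\{\mu:(\mu,\mu)\text{ is ferromagnetic}\}.$$
Appendix A recalls why $\mu_N>0$, and why $\mu_N<\infty$ at least for all sufficiently small $\rho$.

The model has a standard reading as a channel. Let the spins $\theta_a$ be independent and uniform, let $Y_e=\theta_eJ_e$, and put $F=\theta_x\theta_{x'}$. Given $\theta$, the output $Y_e$ has density $w_\mu(y\theta_e)$, and
$$w_\mu(y\theta_e)=\bar w_\mu(y)\,(1+\theta_e\tanh\mu y),\qquad \bar w_\mu(y)=\tfrac12\big(w_\mu(y)+w_\mu(-y)\big). \tag{1}$$
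Put $g_\beta(Y)=\langle\sigma_x\sigma_{x'}\rangle_{\beta,Y}$ and $\hat F=\mathbb E[F\mid Y]$. The substitution $\sigma\to\theta\sigma$ and Bayes' rule give
$$G_L(\beta,\mu)=\mathbb E[F\,g_\beta(Y)],\qquad G_L(\mu,\mu)=\mathbb E[\hat F^2]. \tag{2}$$
A smaller $\mu$ can be simulated by adding noise, so $G_L(\mu,\mu)$ is nondecreasing. By (2), $G_L(\beta,\mu)^2\le G_L(\mu,\mu)$, which gives Nishimori's inequality $\mu_c(\beta)\ge\mu_N$. A vertical boundary means equality for all $\beta\ge\mu_N$.

## III. Main Result

**Theorem 1.** *Let $\nu_0$ be Gaussian and $0<\rho<1$.*

*(a) For every compact interval $I\subset(0,\infty)$ there are $c>0$ and $L_0$ such that, for all $\mu\in I$, $\beta\in(0,\infty]$, $L\ge L_0$ and $x,x'$,*
$$G_L(\beta,\mu)^2\le G_L(\mu-\delta,\mu-\delta),\qquad \delta=c\min\{(\beta-\mu)^2,1\}.$$

*(b) If $\mu_N<\infty$, there is $c'>0$ such that, for all $\beta\in(0,\infty]$,*
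$$\mu_c(\beta)\ \ge\ \mu_N+c'\min\{(\beta-\mu_N)^2,1\}.$$

*Proof Outline:*

- In Section IV we perturb the channel in a periodic array of cells, without changing the performance of $g_\beta$.
- In Section V we show that the influence of one pair of spins at a cell controls the influence of the whole surrounding cube.
- In Section VI we deduce that the perturbation costs the optimal decoder at least as much as a uniform decrease of $\mu$.
- In Section VII we construct the perturbation at vertices of degree two. ∎

*Remark 1.* Take $\mu=\mu_N+\varepsilon$ with $0<\varepsilon<c'$. The model is ferromagnetic at $\beta=\mu$. By (b), it is not ferromagnetic at any $\beta$ with $|\beta-\mu_N|>\sqrt{\varepsilon/c'}$. Thus order appears on cooling and then disappears for good, at a positive temperature.

*Example 1.* Suppose a vertex has only two edges, with outputs $y_1,y_2$. The rest of the Gibbs measure depends on them only through $\tanh\beta y_1\tanh\beta y_2$. The posterior depends on them through $\tanh\mu y_1\tanh\mu y_2$. For $\beta\ne\mu$ these functions have different level curves, so the decoder $g_\beta$ discards information.

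### A. Two Further Models

**Theorem 2.** *Let $\nu_0$ be binary, $0<\rho<1$ and $\mu_N<\infty$. Then $\mu_c(\beta)>\mu_N$ for a dense set of $\beta\in(0,\infty)$.*

**Theorem 3.** *Let $\nu_0$ be Gaussian and $\rho=0$. Fix $\beta\in(0,\infty)$, a compact interval $I\subset(0,\infty)\setminus\{\beta\}$ and an integer $K\ge1$. There are $C,\delta_0,L_0>0$ such that, for all $\mu\in I$, $0<\delta\le\delta_0$, $L\ge L_0$ and $x,x'$,*
$$|G_L(\beta,\mu)|\le G_L(\mu-\delta,\mu-\delta)^{1/2}+CL^d\delta^K .$$

*Remark 2.* Theorem 3 allows $\delta=L^{-a}$ for any $a>0$, with an error smaller than any power of $L$. It does not allow a fixed $\delta$ as $L\to\infty$, so it does not prove $\mu_c(\beta)>\mu_N$.

## IV. Auxiliary Channel Construction

Let $Q_k=\{-k,\dots,k\}^d$ and fix an integer $r\ge0$. The *cell* $B$ is the set of edges with an endpoint in $Q_r$. Its boundary is $S=Q_{r+1}\setminus Q_r$. Fix two distinct *terminals* $u,v\in S$ and write $\chi(\sigma)=\sigma_u\sigma_v$. In Sections IV–VI, the positive constants $c,C$ depend only on $d,r,\nu$ and a compact interval $I\subset(0,\infty)$.

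For $b>0$, $y\in\mathbb R^B$ and $\sigma\in\{\pm1\}^S$, sum $\prod_{e\in B}(1+\sigma_e\tanh by_e)$ over the spins in $Q_r$. Normalize the result to have mean one over $\sigma$, and call it $Z_b(y|\sigma)$. Write
$$Z_b(y|\sigma)=1+\tau_b(y)\chi(\sigma)+R_b(y,\sigma),$$
where $\tau_b$ is the Fourier coefficient of $\chi$.

If the nonzero edges of $y$ meet $S$ only at $u$ and $v$, then $R_b=0$. In that case $\tau_b$ is the correlation of the terminals in the network $y$, and it is multiplicative under series composition.

By (1), the density of $Y_B$ given $\theta_S=\sigma$ has the form $W_\mu(y|\sigma)=a_\mu(y)Z_\mu(y|\sigma)$. For $|m|\le1$ and $|\tau|<1$ put
$$h_m(\tau)=\frac{\tau(2+m\tau)}{(1+m\tau)^2},\qquad\text{so that}\qquad h_m'(\tau)=\frac{2}{(1+m\tau)^3}\ge\frac14. \tag{3}$$

**Definition 1.** A *perturbation* is a measurable function $\psi:\mathbb R^B\to[-1,1]$ that vanishes outside $[-5,5]^B$, with $\int\psi\,d\nu=0$ and $\|\psi\|=\int|\psi|\,d\nu>0$.

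1. It has *gain* $\lambda\in(0,1]$ at $\mu$ if $\int\psi\,h_m(\tau_\mu)\,d\nu\ge\lambda\|\psi\|$ for all $m\in[-1,1]$.
2. Its *remainder* at $\mu$ is the supremum of $|R_\mu(y,\sigma)|$ over all $\sigma$ and all $y$ with $\psi(y)\ne0$.
3. Its *defect* at $\beta<\infty$ is
$$\Delta_\beta(\psi)=\sup_{\pi,\phi}\left|\int\psi(y)\,\frac{\pi[\phi\,Z_\beta(y|\cdot)]}{\pi[Z_\beta(y|\cdot)]}\,\nu(dy)\right|.$$
Here $\pi[\cdot]$ denotes expectation under a probability $\pi$ on $\{\pm1\}^S$, and $|\phi|\le1$.

The auxiliary channel on a cell is
$$W_{\mu,s}(y|\sigma)=W_\mu(y|\sigma)-s\,\psi(y)\chi(\sigma). \tag{4}$$
On $[-5,5]^B$ the density $W_\mu$ is bounded above and below by positive constants. Hence there is $s_0\in(0,1]$ such that (4) is a probability density, at least $W_\mu/2$, for $0\le s\le s_0$ and $\mu\in I':=[\tfrac12\min I,\max I]$.

We now place the cells. Every $L\ge L_0:=(2r+6)^2$ is a sum of terms equal to $2r+5$ or $2r+6$. Choose a product set of centers $z$ with these gaps in each coordinate. The cubes $z+Q_{r+3}$ then cover all edges. Translating the centers in the first coordinate for $x$, and in the second for $x'$, we can arrange that neither vertex lies in any $z+Q_r$.

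Let $\mathbb E_{\mu,s}$ refer to the model that uses (4) on every cell $z+B$ and the original channel on all other edges. Spins inside the sets $z+Q_r$ play no further role. In this model define
$$\Phi(\mu,s)=\mathbb E_{\mu,s}[\hat F^2],\qquad \hat F=\mathbb E_{\mu,s}[F\mid Y].$$
By (2), $\Phi(\mu,0)=G_L(\mu,\mu)$.

**Lemma 1.** *For $\beta<\infty$, $\mu\in I$ and $0\le s\le s_0$,*
$$|G_L(\beta,\mu)|\le\Phi(\mu,s)^{1/2}+L^d\Delta_\beta(\psi).$$

*Proof.* Fix all outputs outside one cell. Since $x,x'$ are not inside it, $g_\beta$ as a function of the cell's outputs is a ratio of the form appearing in the defect. Replacing $W_\mu$ by $W_{\mu,s}$ on this cell therefore changes $\mathbb E[Fg_\beta]$ by at most $s\Delta_\beta(\psi)$.

Make the replacement in each of the at most $L^d$ cells in turn. Finally, $|g_\beta|\le1$ gives
$$|\mathbb E_{\mu,s}[Fg_\beta]|=|\mathbb E_{\mu,s}[\hat Fg_\beta]|\le\Phi(\mu,s)^{1/2}.\qquad∎$$

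## V. Connecting the Terminals and the Surrounding Cube

Fix a center, translate it to the origin, and put $V=Q_{r+3}\setminus Q_r$. Let $E_1$ be the set of edges with both endpoints in $V$, and $E_2$ the set of edges leaving $Q_{r+3}$. By the spacing of the centers, no edge of $E_1\cup E_2$ belongs to a cell, and no other cell has a boundary vertex in $V$.

Let $\mathcal O$ denote the outputs outside $B\cup E_1\cup E_2$. Define
$$f(\sigma)=\mathbb E_{\mu,s}[F\mid\theta_V=\sigma,\,Y_{E_2},\,\mathcal O],\qquad \omega=\max f-\min f,$$
$$\Gamma=\operatorname{Cov}_{\mu,s}\big(F,\chi(\theta)\mid Y_{E_1},Y_{E_2},\mathcal O\big).$$
All channels and $F$ are invariant under $\theta\to-\theta$, so $f$ is even.

**Lemma 2.** *For $\mu\in I'$ and $0\le s\le s_0$, we have $\mathbb E_{\mu,s}[\omega^2]\le C\,\mathbb E_{\mu,s}[\Gamma^2]$.*

*Proof.* We prove this conditionally on $\mathcal O$, writing $\mathbb E_0$ for the conditional expectation. Under $\mathbb E_0$ the spins $\theta_V$ are uniform and independent of all others. Put $t_e=\tanh\mu Y_e$, and write $t$ for these variables on $E_2$ and $t'$ for those on $E_1$.

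We use the following fact. On polynomials in these variables of degree at most two in each, three norms are equivalent:

- the maximum over $[-1,1]$ in each variable;
- the maximum over $[-\frac12,\frac12]$ in each variable;
- the $L^2$ norm when the $Y_e$ are independent with law $\bar w_\mu\nu$.

The third is a norm because $\nu$ has at least three support points. The constants are uniform on $I'$ by continuity.

*Part 1: an upper bound on $\omega$.* Define
$$U_t(\sigma)=\mathbb E_0\Big[\prod_{e\in E_2}(1+t_e\theta_e)\,\Big|\,\theta_V=\sigma\Big],$$
with $t$ treated as a parameter. By (1), the same expression with a factor $F$ equals $U_t(\sigma)f(\sigma)$. Hence
$$\Omega_t(\sigma,\sigma')=U_t(\sigma)U_t(\sigma')\big(f(\sigma)-f(\sigma')\big)$$
is a polynomial of degree at most two in each $t_e$. Let $N$ be the maximum of $|\Omega_t(\sigma,\sigma')|$ over $\sigma,\sigma'$ and $t\in[-1,1]^{E_2}$.

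Since $U_t\ge\prod_e(1-|t_e|)\ge\exp(-2\mu\sum_{E_2}|Y_e|)$, we have $\omega\le N\exp(4\mu\sum_{E_2}|Y_e|)$. The variables $|Y_e|=|J_e|$ are independent of one another and of $\mathcal O$, and have all exponential moments. Therefore
$$\mathbb E_0[\omega^2]\le CN^2. \tag{5}$$

*Part 2: a lower bound on $\Gamma$.* Put $H(\sigma)=\prod_{e\in E_1}(1+t'_e\sigma_e)$ and $A=2^{-|V|}\sum_\sigma U_t(\sigma)H(\sigma)$. Then $A\le C$, and $\Gamma=P/A^2$, where
$$P(t,t')=\tfrac12\,4^{-|V|}\sum_{\sigma,\sigma'}\Omega_t(\sigma,\sigma')\big(\chi(\sigma)-\chi(\sigma')\big)H(\sigma)H(\sigma').$$
The conditional law of $Y_{E_1\cup E_2}$ has density $A$ with respect to the product of the measures $\bar w_\mu\nu$. Integrating against that product and using the equivalence of norms,
$$\mathbb E_0[\Gamma^2]=\int P^2A^{-3}\ge c\int P^2\ge c\,\|P\|_\infty^2, \tag{6}$$
where the maximum is over $[-1,1]$ in every variable.

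*Part 3: local surgery.* The graph on $V$ is 2-connected, since it is built by successively gluing unit squares along edges. By the $st$-numbering theorem [14], its vertices have an ordering $u=v_1,\dots,v_n=v$ in which every other vertex has an earlier and a later neighbor. Thus $D_k=\{v_1,\dots,v_k\}$ and $V\setminus D_k$ are connected for $1\le k<n$.

Fix $\sigma$ and $k$, and let $\sigma^k$ be $\sigma$ with $D_k$ flipped. Set $t'_e=0$ on edges between $D_k$ and its complement, and $t'_e=\sigma_e$ on the other edges of $E_1$. Then $H$ is supported on $\pm\sigma,\pm\sigma^k$, where it takes a common value at least one. As $\chi(\sigma^k)=-\chi(\sigma)$ and $\Omega_t$ is even in each argument,
$$|\Omega_t(\sigma,\sigma^k)|\le C\|P\|_\infty .$$

When all $|t_e|\le\frac12$ we have $c\le U_t\le C$, so $|f(\sigma)-f(\sigma^k)|\le C\|P\|_\infty$. The flips of the sets $D_k$, together with the global flip, generate all spin flips. Hence $|\Omega_t(\sigma,\sigma')|\le C\|P\|_\infty$ for all $\sigma,\sigma'$ and all such $t$. The equivalence of norms gives $N\le C\|P\|_\infty$. Together with (5) and (6), this proves the lemma. ∎

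## VI. From Cells to the Lattice

**Theorem 4.** *There is $c_0>0$, depending only on $d,r,\nu,I$, with the following property. Let $\mu\in I$, and let $\psi$ have gain $\lambda$ and remainder $\eta\le c_0\lambda$ at $\mu$. Then for $0\le\delta\le c_0\lambda^2\|\psi\|$, $\beta<\infty$, $L\ge L_0$ and all $x,x'$,*
$$|G_L(\beta,\mu)|\le G_L(\mu-\delta,\mu-\delta)^{1/2}+L^d\Delta_\beta(\psi).$$

*Proof.* Put $s=c_1\lambda$. The constant $c_1\le\min\{s_0,\frac12\min I\}$ is chosen below, and $c_0\le c_1$. We differentiate $\Phi$ at points $(\mu',s')\in[\mu-\delta,\mu]\times[0,s]$.

Assign each edge to one cube $z+Q_{r+3}$ containing it. This splits the derivatives as $\partial_\mu=\sum_z\partial_{\mu,z}$ and $\partial_s=\sum_z\partial_{s,z}$. For each $z$, define $f,\omega_z,\Gamma_z$ as in Section V.

*Part 1: a derivative formula.* Suppose a parameter enters only the density $\ell(y|\theta_V)$ of a block of outputs within $B\cup E_1$. Let $\pi$ be the law of $\theta_V$ given the outputs outside this block. We have
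$$\Phi=\mathbb E[f(\theta_V)^2]-\mathbb E[(\hat F-f(\theta_V))^2].$$
The first term does not depend on the parameter. In the second, $\hat F$ is the conditional mean of $f(\theta_V)$, so differentiating $\hat F$ contributes zero. Hence
$$\dot\Phi=-\mathbb E\int\pi\big[(\hat F(y)-f)^2\,\dot\ell(y|\cdot)\big]\,\nu(dy). \tag{7}$$
Now $|\hat F-f|\le\omega_z$, and $\int|\partial_{\mu,z}\ell|\,d\nu\le C$. Therefore
$$|\partial_{\mu,z}\Phi|\le C\,\mathbb E[\omega_z^2]. \tag{8}$$

*Part 2: the effect of the perturbation.* Apply (7) to the block $B$, for which $\dot\ell=-\psi\chi$. Put $\bar f=\pi[f]$, $m=\pi[\chi]$ and $D(y)=\hat F(y)-\bar f$. Since $\Gamma_z=\pi[(f-\bar f)\chi]$,
$$\pi\big[(\hat F(y)-f)^2\chi\big]=mD(y)^2-2D(y)\Gamma_z+\pi[(f-\bar f)^2\chi].$$
The last term does not depend on $y$, so its integral against $\psi$ vanishes.

Write $\zeta=\eta+s+\delta$ and $\tau=\tau_\mu(y)$. Where $\psi(y)\ne0$, we have $a_\mu(y)\ge c$, $1-|\tau|\ge c$, and
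$$W_{\mu',s'}(y|\sigma)=a_\mu(y)\big(1+\tau\chi(\sigma)+O(\zeta)\big).$$
Consequently,
$$D(y)=\frac{\pi[(f-\bar f)W_{\mu',s'}(y|\cdot)]}{\pi[W_{\mu',s'}(y|\cdot)]}=\frac{\tau\Gamma_z}{1+m\tau}+O(\zeta\omega_z).$$
As $|\Gamma_z|\le\omega_z$, it follows that
$$mD^2-2D\Gamma_z=-h_m(\tau)\Gamma_z^2+O(\zeta\omega_z^2).$$
The definition of gain now gives
$$\partial_{s,z}\Phi\le-\|\psi\|\big(\lambda\,\mathbb E[\Gamma_z^2]-C\zeta\,\mathbb E[\omega_z^2]\big).$$
We have $\zeta\le3c_1\lambda$. By Lemma 2, we can fix $c_1$ small enough that
$$\partial_{s,z}\Phi\le-c\lambda\|\psi\|\,\mathbb E[\omega_z^2]. \tag{9}$$

*Part 3: integration.* By (8) and (9), for $\xi\in[0,1]$,
$$\frac{d}{d\xi}\Phi\big(\mu-(1-\xi)\delta,\ \xi s\big)\le\big(C\delta-c\,c_1\lambda^2\|\psi\|\big)\sum_z\mathbb E[\omega_z^2].$$
This is nonpositive once $c_0$ is small enough. Hence
$$\Phi(\mu,s)\le\Phi(\mu-\delta,0)=G_L(\mu-\delta,\mu-\delta),$$
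and Lemma 1 completes the proof. ∎

## VII. Proof of the Main Theorem

Take $r=0$, so that the cell consists of the $2d$ edges at one vertex. Let $y_1,y_2$ be the outputs on the edges leading to $u,v$. Our perturbation is supported where all other outputs are zero. This event has positive probability because $\rho>0$. On it,
$$R_b=0,\qquad \tau_b(y)=\tanh by_1\,\tanh by_2 .$$
Let $\beta<\infty$. The case $\beta=\mu$ is covered by (2), so assume that $\kappa=\min\{|\beta-\mu|,1\}$ is positive. Constants below do not depend on $\beta$.

*Part 1: transport along level curves.* On the square $\mathcal A=[3,4]\times[1,2]$ define $T(y_1,y_2)=(y_1+1,y_2')$ by the condition $\tau_\beta(Ty)=\tau_\beta(y)$. Explicitly,
$$\tanh\beta y_2'=k\tanh\beta y_2,\qquad k=\frac{\tanh\beta y_1}{\tanh\beta(y_1+1)}.$$
The map $T$ is injective, with image in $[4,5]\times(0,2]$. Put $t=\tanh\beta y_2$. Concavity of $\tanh$ gives $k\ge\frac34$, and also $k\ge\tanh\beta y_1\ge t$. The Jacobian of $T$ therefore satisfies
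$$\frac{k(1-t^2)}{1-k^2t^2}\ge\frac{k}{1+t^2}\ge\frac38 .$$

Let $\Lambda$ be Lebesgue measure on $\mathcal A$, and define $\psi$ by
$$\psi\,d\nu=c_2\operatorname{sgn}(\beta-\mu)\,\big(d(T_*\Lambda)-d\Lambda\big).$$
By the Jacobian bound, a constant $c_2=c_2(d,\rho)>0$ ensures $|\psi|\le1$. Then $\|\psi\|=2c_2$, and the remainder is zero. On the support of $\psi$, $Z_\beta$ is a function of $\tau_\beta$, which $T$ preserves. Hence $\Delta_\beta(\psi)=0$.

*Part 2: the gain.* Follow the level curve of $\tau_\beta$ from $y$ to $Ty$. Its coordinates $(a,b)$ satisfy $3\le a\le5$, $0<b\le2$, and $db/da=-\sinh2\beta b/\sinh2\beta a$. Thus
$$\frac{d}{da}\log\tau_\mu=\frac{2\mu}{\sinh2\mu a}\big(1-e^{-\Xi}\big),\qquad \Xi=\int_b^a\big(2\beta\coth2\beta p-2\mu\coth2\mu p\big)\,dp .$$

The function $q\mapsto q\coth q$ has positive derivative on $(0,\infty)$. So the integrand has the sign of $\beta-\mu$, and on $[2,3]\subset[b,a]$ its modulus is at least $c\kappa$. Since $\tau_\mu\ge c$ on $\mathcal A$, we obtain
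$$\operatorname{sgn}(\beta-\mu)\big(\tau_\mu(Ty)-\tau_\mu(y)\big)\ge c\kappa\qquad(y\in\mathcal A).$$
By (3), $\psi$ has gain $c\kappa$. Theorem 4 now gives (a) for finite $\beta$. The case $\beta=\infty$ follows by dominated convergence at fixed $L$.

*Part 3: the phase boundary.* Apply (a) with $I=[\mu_N,\mu_N+1]$. Put $\kappa_N=\min\{|\beta-\mu_N|,1\}$ and $c'=\min\{c/4,1/2\}$.

If $\mu_N\le\mu<\mu_N+c'\kappa_N^2$, then $\kappa\ge\kappa_N/2$, and so $\mu-\delta<\mu_N$. Averaging (a) over $x,x'$ gives
$$\bar G_L(\beta,\mu)^2\le\bar G_L(\mu-\delta,\mu-\delta)\to0 .$$
Values $\mu<\mu_N$ are covered by Nishimori's inequality. This proves (b). ∎

## VIII. Binary Couplings

We prove Theorem 2. With $t=\tanh b$, a unit square of positive couplings has correlation
$$q(t)=\frac{t+t^3}{1+t^4}\in(t,1)$$
between adjacent corners. The function $\alpha(b)=\log q(t)/\log t$ is real-analytic with values in $(0,1)$. It tends to $1$ as $b\to0$ and to $0$ as $b\to\infty$. It is therefore constant on no interval, and the set of $\beta$ for which $\alpha(\beta)$ is rational and different from $\alpha(\mu_N)$ is dense.

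Fix such a $\beta$. Choose positive integers $n,j$ with $n(1-\alpha(\beta))=2j$. Let $r=n+j+1$, and take the terminals $\pm(r+1)\mathbf e_1$. We define two cell outputs, equal to $1$ on the following networks and $0$ elsewhere.

- The output $y^{(1)}$ is the straight path between the terminals.
- The output $y^{(2)}$ starts from the path that steps into $Q_r$, goes $j$ steps in direction $\mathbf e_2$, then $2r$ steps in direction $\mathbf e_1$, comes back $j$ steps, and exits. We complete $n$ pairwise disjoint edges of its long segment to unit squares, on the side away from the axis.

Both remainders vanish, and the series law gives
$$\tau_b(y^{(1)})=t^{2r+2},\qquad \tau_b(y^{(2)})=t^{2r+2+2j-n(1-\alpha(b))}.$$
These agree at $b=\beta$. They differ, with a fixed sign, for $b$ in a compact interval $I$ around $\mu_N$.

Let $\psi\,d\nu$ be a small multiple of the difference of the two point masses, positive at the output with the larger $\tau_{\mu_N}$. Its defect at $\beta$ is zero. By (3), its gain is bounded below on $I$. Theorem 4 gives a fixed $\delta>0$ with $G_L(\beta,\mu)^2\le G_L(\mu-\delta,\mu-\delta)$ for all $\mu\in I$. Hence $\mu_c(\beta)>\mu_N$. ∎

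## IX. The Undiluted Model

We prove Theorem 3. Without dilution there are no vertices of degree two, and we use vertices at which all couplings but one are small. By compactness it suffices to treat $\mu$ near a fixed $\mu_0\in I$. Constants may now depend on $\beta$, $\mu_0$ and $k=K(4d-1)$.

The function $\tanh\mu_0y$ is not a polynomial in $\tanh\beta y$ on $[1,2]$. Otherwise the identity would extend to the complex plane, and the two functions would have the same poles, forcing $\mu_0=\beta$.

Let $\psi_1$ be the component of $\tanh\mu_0y$, in $L^2([1,2],\nu)$, orthogonal to the polynomials in $\tanh\beta y$ of degree at most $k$. Scale it to have maximum modulus one, and extend it by zero. Then $\int\psi_1\,d\nu=0$, and $\int\psi_1(y)\tanh\mu y\,d\nu\ge c$ for $\mu$ near $\mu_0$.

Take $r=0$, with $y_1,y_2$ as in Section VII. For small $\varepsilon>0$ set
$$\psi(y)=\psi_1(y_1)\,\mathbf 1\{\varepsilon\le y_2\le2\varepsilon\}\prod_{i=3}^{2d}\mathbf 1\{|y_i|\le\varepsilon^2\}.$$
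Then $\|\psi\|\ge c\varepsilon^{4d-3}$. Writing $\sigma_i$ for the spin at the end of the $i$th edge, we have
$$Z_b(y|\sigma)=1+X_b,\qquad X_b=\sum_{\substack{\mathcal I\subset\{1,\dots,2d\}\\ |\mathcal I|\ge2\text{ even}}}\ \prod_{i\in\mathcal I}\sigma_i\tanh by_i .$$

Every term of $X_\mu$ other than $\mathcal I=\{1,2\}$ contains an index $i\ge3$. So the remainder is $O(\varepsilon^2)$. Moreover $\tau_\mu=\tanh\mu y_1\tanh\mu y_2=O(\varepsilon)$, and $h_m(\tau)=2\tau+O(\tau^2)$. Hence $\psi$ has gain $c\varepsilon$ for small $\varepsilon$.

For the defect, note that $X_\beta$ is affine in $\tanh\beta y_1$ and is $O(\varepsilon)$. Uniformly in $\pi$ and $\phi$,
$$\frac{\pi[\phi(1+X_\beta)]}{1+\pi[X_\beta]}=\pi[\phi(1+X_\beta)]\sum_{i=0}^{k-1}\big(-\pi[X_\beta]\big)^i+O(\varepsilon^k).$$
The main term is a polynomial of degree at most $k$ in $\tanh\beta y_1$, so its integral against $\psi_1$ vanishes. Thus $\Delta_\beta(\psi)\le C\varepsilon^k$.

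For all small $\varepsilon$, Theorem 4 applies with $\delta=c\varepsilon^{4d-1}$. Its error term is at most $CL^d\varepsilon^k\le C'L^d\delta^K$. ∎

## Appendix A

We recall the standard percolation and Peierls arguments that locate $\mu_N$; compare [15].

By (1), given $|Y_e|$, the sign of $Y_e$ can be simulated by revealing $\theta_e$ with probability $|\tanh\mu Y_e|$ and tossing a fair coin otherwise. So $G_L(\mu,\mu)$ is at most the probability that $x$ and $x'$ are connected in bond percolation with parameter $\mathbb E|\tanh\mu J_e|$. For small $\mu$ this parameter is below $1/(2d-1)$, and $\bar G_L(\mu,\mu)\to0$. Hence $\mu_N>0$.

Next let $x,x'$ lie on a coordinate line. Estimate $F$ from a ground state of $Y$ on a planar $L\times L$ grid containing that line. If the estimate is wrong, some minimal edge cut separating $x$ from $x'$ has $\sum J_e\le0$. For a cut of $n$ edges, this has probability at most $(\mathbb Ee^{-\mu J_e})^n$.

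There are at most $C^n$ such cuts, since each is a dual path or circuit passing within distance $O(n)$ of $x$ or $x'$. Also $\mathbb Ee^{-\mu J_e}\to\rho$ as $\mu\to\infty$. For small $\rho$ and large $\mu$, the error probability is therefore below $1/(4d)$.

For arbitrary $x,x'$, multiply at most $d$ such estimates. The product is correct with probability at least $3/4$, so $G_L(\mu,\mu)\ge1/4$ by (2). Hence $\mu_N<\infty$.
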